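# Bulk asymptotics of the KPZ line ensemble and the Gaussian free field in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this paper we determine the behavior of the high indexed curves of the $\mathrm{KPZ}_t$ line ensemble $\mathcal H$ for fixed $t>0$. We prove that almost surely, locally uniformly in $x$,
$$\mathcal H_n(x)=-\frac{x^2}{2t}+\log\frac{(n-1)!}{t^{n-1}}-\frac2\pi\sqrt{nt}+\mathfrak c(t)+o(1),$$
where $\mathfrak c(t)$ is deterministic, and that $\mathcal H_n(0)$ is asymptotically Gaussian with variance $\frac1{2\pi}\sqrt{t/n}\log n$. This proves two conjectures of Dauvergne and Syed and answers their question on the bulk heights.

As applications, we show that the fluctuations of the whole ensemble converge to the axially symmetric part of the Gaussian free field in $\mathbb R^3$, and we prove a central limit theorem for the free energy of many non-intersecting continuum polymers.

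## 1. Introduction

Several solvable models in the Kardar-Parisi-Zhang (KPZ) universality class appear as the first curve of a Gibbsian line ensemble, a family of random curves whose law is preserved by local resampling. The basic example is the Airy line ensemble [PS, CH14]. Its determinantal structure gives precise information about the *bulk*, meaning the curves of large index. The $n$-th curve lies at depth of order $n^{2/3}$, and its fluctuations vanish as $n\to\infty$ [Sos].

The positive temperature counterpart is the KPZ line ensemble $\mathcal H$ of Corwin and Hammond [CH16], see also [OW, Nic]. Its first curve is the narrow wedge solution of the KPZ equation at time $t$. Its curves may cross, at an exponential cost, and the determinantal methods are not available. Wu [Wu19] showed that the discrete log-gamma line ensemble has a Gibbs property with convex Hamiltonians, and used it to pass from the first curve to all curves under the weak noise scaling. Together with Dimitrov's characterization [Dim], this realizes $\mathcal H$ as a limit of log-gamma line ensembles. These results concern a fixed number of curves.

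The study of the bulk was begun by Dauvergne and Syed [DS]. They proved that $\mathcal H_n(0)$ is within $n^{3/4+\varepsilon}$ of $\log((n-1)!/t^{n-1})$, so that the curves eventually rise with their index. In [DS, Section 1.3] they conjectured that, almost surely,
$$\mathcal H_{n+1}(0)-\mathcal H_n(0)-\log(n/t)\to0,\qquad \mathcal H_n(x)-\mathcal H_n(0)\to-\frac{x^2}{2t}\ \text{ locally uniformly}.\tag{1.1}$$
They also asked whether the heights contain a further deterministic correction, or a random term that survives as $n\to\infty$.

In this paper we settle these problems and identify the fluctuations. Our main results are Theorems 2.1 and 2.2. In summary:

1. Both statements in (1.1) hold. The deterministic correction is $-\frac2\pi\sqrt{nt}+\mathfrak c(t)+o(1)$, and no random term survives.
2. Every linear statistic that does not distinguish between the first $m$ curves is Gaussian up to an error $O(m^{-1/4})$, with an explicit covariance.

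We then place the $n$-th curve on the cylinder of radius $2\sqrt{nt}$ around an axis in $\mathbb R^3$. In these coordinates the fluctuations converge to circle averages of the three-dimensional Gaussian free field (Theorem 5.1). On the axis the limiting covariance is $t/|x|$, in agreement with the decay proved by Gu and Pu [GP] for the first curve.

As in [Wu19], we use the convex Gibbs structure of the log-gamma line ensemble, and carry the resulting estimates through the weak noise limit. There, convexity yields a monotone coupling. Here we use it through the Prékopa and Brascamp-Lieb inequalities, which give bounds that improve with the index. Resampling then writes each linear statistic as a Gaussian score plus a small remainder. Only the ergodicity of the first curve is needed to fix the overall height.

Some ingredients have close precedents. Integration by parts for $\mathcal H$, and the recentering that leads to the potential $n(e^y-1-y)$, come from [DS]. Log-concavity was used by Wu [Wu23] to obtain a modulus of continuity uniform in the index. Convexity methods for fluctuations of gradient fields go back to [BL, NS], and our normal approximation is a form of Stein's method, as in [LLW].

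We do not evaluate $\mathfrak c(t)$. Unlike the estimate of [DS], ours are not uniform for large $t$.

### Notation

We fix $t>0$. Constants $C$ and those in $O(\cdot)$ may depend on $t$. We set
$$c_n=n/t,\qquad V(y)=e^y-1-y,\qquad \nabla v_k=v_{k+1}-v_k .$$
The norm of $L^2(\mathbb R)$ is $\|\cdot\|$, and that of $L^p(\mathbb P)$ is $\|\cdot\|_p$. We write $L_n^{(\alpha)}$ for the Laguerre polynomials and $L_n=L_n^{(0)}$. The identities we use for them are in [Sze, Chapters 5 and 8].

### Outline

Section 2 lists the inputs and states the main results. Section 3 derives them from two key propositions, which are proved in Section 4. Section 5 contains the applications. Appendix A proves the estimates on the Gaussian covariance.

## 2. The KPZ line ensemble and the main results

### 2.1. Basics about the KPZ line ensemble

We normalize $\mathcal H=(\mathcal H_n)_{n\ge1}$ as in [DS]. Thus $e^{\mathcal H_1}$ is the time $t$ solution of $\partial_tZ=\frac12\partial_x^2Z+Z\xi$ started from $\delta_0$, where $\xi$ is space-time white noise. Define
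$$\varphi_n(x)=\mathcal H_n(x)+\frac{x^2}{2t}-\log\frac{(n-1)!}{t^{n-1}},\qquad \eta_n=\nabla\varphi_n=\mathcal H_{n+1}-\mathcal H_n-\log c_n .$$
We use the following known facts.

**I1** ([CH16, Nic]). The process $x\mapsto(\varphi_n(x))_{n\ge1}$ is stationary. Moreover, $\mathcal H$ has the Brownian Gibbs property with Hamiltonian $e^x$. That is, given $\mathcal H$ outside $\{1,\dots,m\}\times(a,b)$, the first $m$ curves on $[a,b]$ are independent Brownian bridges reweighted by
$$\exp\Big(-\sum_{k=1}^m\int_a^be^{\mathcal H_{k+1}-\mathcal H_k}dx\Big).$$

**I2** ([DS]). For all $n$ and $x$, $\mathbb E\,e^{\eta_n(x)}=1$.

**I3** ([CKNP]). The stationary process $\varphi_1$ is ergodic.

We omit the argument $x$ inside expectations that do not depend on it.

### 2.2. The log-gamma line ensemble

Let $\gamma=\sqrt N$, $K=\lfloor Nt/8\rfloor$, $d=2/\gamma$ and $d'=2/(\gamma-1)$. Put independent inverse gamma weights of shape $\gamma$ on a $2K\times K$ rectangle. Let $\tau_k(n)$ be the partition function of $k$ disjoint up-right paths from $(1,1),\dots,(1,k)$ to $(n,K-k+1),\dots,(n,K)$, with $\tau_0=1$. Define
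$$\mathcal L^N_k(jd)=\log\frac{\tau_k(K+j)}{\tau_{k-1}(K+j)}-j\log d'-b_N,$$
and interpolate linearly.

**I4** ([Wu19, Section 5] and [Dim, Theorem 1.1]). For suitable constants $b_N$, $\mathcal L^N$ converges weakly to $\mathcal H$, uniformly on compact sets.

**I5** ([COSZ], in the form of [OSZ, Corollary 3.3]). Up to constants, the $\mathcal L^N_k(jd)$ are coordinates of the logarithm of the geometric RSK array. This random vector has density $e^{-U}$, where $U$ is strictly convex and equals an affine function plus a finite sum $\sum_ee^{r_e}$ with each $r_e$ affine. For $k$ and $x\in d\mathbb Z$ in a bounded set and $N$ large, the terms of this sum include
$$\frac1{d'}\,e^{\mathcal L^N_k(x)-\mathcal L^N_k(x+d)}\qquad\text{and}\qquad d'\,e^{\mathcal L^N_{k+1}(x+d)-\mathcal L^N_k(x)} .\tag{2.1}$$
We call these the horizontal and vertical terms.

### 2.3. The Gaussian covariance and the main results

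A *test function* is a sequence $v=(v_k)_{k\geq1}$ in $C_c^\infty(\mathbb R)$ with finitely many nonzero terms. Set
$$(Av)_k=c_{k-1}\nabla v_{k-1}-c_k\nabla v_k,\qquad \mathcal E(v)=\sum_k\big(\|v_k'\|^2+c_k\|\nabla v_k\|^2\big),$$
where $c_0=0$. Then $\mathcal E$ is the quadratic form of $-\partial_x^2+A$. By the Laguerre recurrence, the sequence $k\mapsto L_{k-1}(\lambda)$ solves $Av=(\lambda/t)v$. The Green function of $-\partial_x^2+A$ is therefore
$$G(k,l;x)=\int_0^\infty L_{k-1}(\lambda)L_{l-1}(\lambda)\,\frac{e^{-|x|\sqrt{\lambda/t}}}{2\sqrt{\lambda/t}}\,e^{-\lambda}d\lambda .\tag{2.2}$$

A *source* is a sequence $\mu=(\mu_k)$ of compactly supported finite signed measures on $\mathbb R$, with finitely many nonzero terms. We write $\langle\mu,v\rangle=\sum_k\int v_k\,d\mu_k$ and
$$X_\mu=\langle\mu,\varphi-\mathbb E\varphi\rangle,\qquad u^\mu_k(x)=\sum_l\int G(k,l;x-y)\,\mu_l(dy),\qquad G(\mu,\nu)=\langle\nu,u^\mu\rangle .$$

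**Theorem 2.1.** *The following statements hold.*

1. *There is a constant $\mathfrak c(t)\in\mathbb R$ such that*
$$\mathbb E\,\mathcal H_n(0)=\log\frac{(n-1)!}{t^{n-1}}-\frac2\pi\sqrt{nt}+\mathfrak c(t)+O(n^{-1/10}).$$
2. *We have $\operatorname{Var}\mathcal H_n(0)=\frac1{2\pi}\sqrt{t/n}\,(\log n+O(1))$. After centering and normalization, $\mathcal H_n(0)$ converges weakly to a standard Gaussian.*
3. *For every $B>0$, almost surely as $n\to\infty$,*
$$\sup_{|x|\le n^B}\Big|\mathcal H_n(x)+\frac{x^2}{2t}-\mathbb E\,\mathcal H_n(0)\Big|=O\big(n^{-1/4}\log^{3/2}n\big),$$
$$\sup_{|x|\le n^B}\Big|\mathcal H_{n+1}(x)-\mathcal H_n(x)-\log\frac nt\Big|=O\big(n^{-1/4}\log n\big).$$
*In particular, both conjectures in (1.1) are true.*

**Theorem 2.2.** *Let $m\ge1$, and let $\mu$ be a source with $\mu_1=\dots=\mu_m$. Then*
$$G(\mu,\mu)\le\operatorname{Var}X_\mu\le(1+Cm^{-1/2})\,G(\mu,\mu),$$
*and for all $\theta\in\mathbb R$,*
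$$\big|\mathbb E\,e^{i\theta X_\mu}-e^{-\theta^2G(\mu,\mu)/2}\big|\le Cm^{-1/4}|\theta|\sqrt{G(\mu,\mu)} .$$
*The constant $C$ depends only on $t$.*

## 3. Proof of Theorems 2.1 and 2.2

We first state two key propositions and record three estimates on $G$. The theorems are proved in the last two subsections.

### 3.1. Two key propositions

**Proposition 3.1.** *The laws of $\varphi_n(0)$ and $\eta_n(0)$ are log-concave. For all $n\ge1$ and $r,T>0$,*
$$\mathbb P\Big(\sup_{0\le x\le T}|\varphi_n(x)-\varphi_n(0)|>r\Big)\le Ce^{-r^2/(CT)},\tag{3.1}$$
$$\mathbb P\big(|\eta_n(0)|>rn^{-1/4}\big)\le Ce^{-r/C},\tag{3.2}$$
$$\mathbb E\big[e^{\eta_n}+e^{-\eta_n}-2\big]\le Cn^{-1/2}.\tag{3.3}$$

By I2 and (3.3), $\mathbb E\eta_n=-\mathbb EV(\eta_n)=O(n^{-1/2})$. For a bounded function $a=(a_k(x))$ with bounded support in $\mathbb N\times\mathbb R$, define
$$R(a)=\sum_kc_k\int a_k(x)\big(V(\eta_k(x))-\mathbb EV(\eta_k)\big)dx .$$

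**Proposition 3.2.** *We have*
$$\mathbb E\,R(a)^2\le C\sum_kk^{1/2}\|a_k\|^2,\tag{3.4}$$
*so $R$ extends to all $a$ for which the right side is finite. For a source $\mu$, let $R_\mu=R(\nabla u^\mu)$. Then*
$$\operatorname{Var}X_\mu=G(\mu,\mu)+\mathbb E R_\mu^2 .\tag{3.5}$$
*Moreover, if $\nu_1,\dots,\nu_p$ are sources and $F\in C^1(\mathbb R^p)$ has a polynomially bounded gradient, then*
$$\mathbb E\big[(X_\mu+R_\mu)F(X_{\nu_1},\dots,X_{\nu_p})\big]=\sum_{i=1}^pG(\mu,\nu_i)\,\mathbb E\,\partial_iF(X_{\nu_1},\dots,X_{\nu_p}).\tag{3.6}$$

Both propositions are proved in Section 4.

### 3.2. Estimates for the Gaussian covariance

Let $g(k,l;x)=\nabla_k\nabla_lG(k,l;x)$ and $\sigma_n^2=g(n,n;0)$. The local limit of $g$ is the following function on $\mathbb Z\times\mathbb R$:
$$\bar g(j,y)=\frac1{2\pi}\int_0^{2\pi}e^{ij\theta}\sin(\theta/2)\,e^{-2|y|\sin(\theta/2)}d\theta .$$
Integrals and convolutions on $\mathbb Z\times\mathbb R$ refer to counting measure times Lebesgue measure. The next three lemmas are proved in Appendix A.

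**Lemma 3.3.** *As $n\to\infty$,*
$$G(n,n;0)=\frac1{2\pi}\sqrt{\frac tn}\,(\log n+O(1)),\qquad \sigma_n^2=\frac2\pi\sqrt{\frac tn}+O(n^{-3/2}),$$
$$\sum_{k,l\le n}G(k,l;0)\sim\frac8{3\pi}\sqrt t\,n^{3/2}.$$

**Lemma 3.4.** *For every source, $\sum_kc_k\|\nabla u_k^\mu\|^2\le G(\mu,\mu)$. If $\mu_1=\dots=\mu_m$, then $\|\nabla u^\mu_k\|$ is non-decreasing for $1\le k\le m$.*

**Lemma 3.5.** *The following statements hold.*

1. *We have $|\bar g(j,y)|\le C(1+j^2+y^2)^{-1}$ and*
$$\int\bar g^2=\frac1\pi,\qquad \frac12\int(\bar g*\bar g)\,\bar g^2=\frac13\int\bar g^3 .$$
2. *We have $\sum_kc_k\|g(k,n;\cdot)\|^2=\sigma_n^2/2$.*
3. *Uniformly in $|k-n|,|l-n|\le n^{1/10}$ and $y\in\mathbb R$,*
$$\sqrt{c_n}\,g\big(k,l;y/\sqrt{c_n}\big)=\bar g(k-l,y)+O(n^{-1/3}).$$

### 3.3. Proof of Theorem 2.2

Suppose that $\|a_k\|$ is non-decreasing for $k\le m$. In (3.4), the terms with $k\le m/2$ are then dominated by those with $m/2<k\le m$. Hence
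$$\mathbb E\,R(a)^2\le Cm^{-1/2}\sum_kc_k\|a_k\|^2 .\tag{3.7}$$
By Lemma 3.4, a source with $\mu_1=\dots=\mu_m$ satisfies
$$\mathbb ER_\mu^2\le Cm^{-1/2}G(\mu,\mu).\tag{3.8}$$
The variance bounds follow from (3.5).

Let $f(\theta)=\mathbb Ee^{i\theta X_\mu}$. Taking $F(y)=e^{i\theta y}$ in (3.6) gives
$$f'(\theta)+\theta\,G(\mu,\mu)f(\theta)=-i\,\mathbb E\big[R_\mu e^{i\theta X_\mu}\big].$$
Solving this equation, we get $|f(\theta)-e^{-\theta^2G(\mu,\mu)/2}|\le|\theta|\,\|R_\mu\|_2$. Now apply (3.8). ∎

### 3.4. Proof of Theorem 2.1

**Proof of (2) and (3).** Part (2) follows from Lemma 3.3 and Theorem 2.2, applied to the unit mass at $(n,0)$ with $m=n-1$.

We use Borell's lemma [Bor]: a real log-concave variable $Y$ satisfies $\mathbb P(|Y|>r\,\mathbb E|Y|)\le Ce^{-r/C}$ with a universal $C$. By part (2), for $n\geq2$,
$$\mathbb P\big(|\varphi_n(x)-\mathbb E\varphi_n|>rn^{-1/4}\sqrt{\log n}\big)\le Ce^{-r/C}.$$
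Apply this bound and (3.2) at the points of $n^{-1}\mathbb Z\cap[-n^B-1,n^B+1]$, with $r$ a large multiple of $\log n$. By (3.1), the oscillation of $\varphi_n$ between two adjacent points exceeds $n^{-1/4}$ with probability at most $Ce^{-\sqrt n/C}$. A union bound and the Borel-Cantelli lemma give (3). ∎

**Proof of (1).** We will show that
$$\mathbb E\eta_n=-\sigma_n^2/2+O(n^{-11/10}).\tag{3.9}$$
Since $\mathbb E\varphi_n=\mathbb E\varphi_1+\sum_{k<n}\mathbb E\eta_k$, part (1) then follows from Lemma 3.3. The main point is that two corrections of order $1/n$ cancel. We assume that $n$ is large.

*Step 1: cumulant expansion.* For $w=(k,x)$, let $X_w$ and $R_w$ correspond to the source $\delta_{(k+1,x)}-\delta_{(k,x)}$. Thus $X_w=\eta_k(x)-\mathbb E\eta_k$. The pairing $G$ of two such sources is $g(w,w'):=g(k,k';x-x')$. For $n/2\le k\le2n$, (3.2), (3.8) and Lemma 3.3 give
$$\|X_w\|_p\le C_pn^{-1/4},\qquad \|R_w\|_2\le Cn^{-1/2}.\tag{3.10}$$

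Write $X=X_z$ and $R=R_z$ for $z=(n,0)$. By (3.5) and (3.6),
$$\mathbb EX^2=\sigma_n^2+\mathbb ER^2,\qquad \mathbb EX^3=-\mathbb E[RX^2],$$
$$\mathbb EX^4=3\sigma_n^2\,\mathbb EX^2-\mathbb E[RX^3]=3(\mathbb EX^2)^2+O(n^{-5/4}).$$
By I2, $\mathbb E\eta_n=-\log\mathbb Ee^X$. We expand to fourth order and bound the remainder with (3.2). The fourth cumulant is $O(n^{-5/4})$, so
$$\mathbb E\eta_n=-\frac{\sigma_n^2}2-\frac12\mathbb ER^2+\frac16\mathbb E[RX^2]+O(n^{-5/4}).\tag{3.11}$$

*Step 2: localization of $R$.* We have $R=R(a)$ with $a_k(x)=g(k,n;x)$. Use the coordinates $(j,y)=(k-n,\sqrt{c_n}\,x)$, and let $\Lambda$ be the box $|j|,|y|\le n^{1/10}$.

By Lemma 3.5 (2) and Lemma 3.3,
$$\sqrt{c_n}\sum_kc_k\|a_k\|^2=\frac1\pi+O(n^{-1}).$$
By Lemma 3.5 (1) and (3), the contribution of $\Lambda$ to the left side is
$$\int_\Lambda\bar g^2+O(n^{-1/3}\log n)=\frac1\pi+O(n^{-1/5}).$$
The complement of $\Lambda$ therefore contributes $O(n^{-1/5})$.

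The function $a\mathbf 1_{\Lambda^c}$ agrees with $a$ for $k\le n/2$. By Lemma 3.4, we may apply (3.7) to it with $m=\lfloor n/2\rfloor$. For $\tilde R=R(a\mathbf 1_\Lambda)$ this gives $\|R-\tilde R\|_2=O(n^{-3/5})$. By (3.10), replacing $R$ with $\tilde R$ in (3.11) costs $O(n^{-11/10})$.

*Step 3: evaluation of the two corrections.* Let $w,w'\in\Lambda$. By (3.2) and $\mathbb E\eta_k=O(n^{-1/2})$,
$$\Big\|V(\eta_k(x))-\mathbb EV(\eta_k)-\tfrac12\big(X_w^2-\mathbb EX_w^2\big)\Big\|_2=O(n^{-3/4}).$$
Apply (3.6) to the source at $w$, first with $F=X_{w'}$ and then with $F=X_wX_{w'}^2$. Using (3.10), we obtain $\mathbb E[X_wX_{w'}]=g(w,w')+O(n^{-3/4})$, and then
$$\operatorname{Cov}(X_w^2,X_{w'}^2)=2g(w,w')^2+O(n^{-5/4}).$$

Write $c_ka_k(x)\,dx=\alpha(j,y)\,dy$. By Lemma 3.5,
$$\int_\Lambda|\alpha-\bar g|=O(n^{-2/15}),\qquad \int_\Lambda|\alpha|=O(\log n).$$
Combining the last three displays with Lemma 3.5 (3), we find, in the coordinates $(j,y)$,
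$$c_n\mathbb E\tilde R^2=\frac12\int_\Lambda\!\int_\Lambda\bar g(w)\,\bar g(w')\,\bar g(w-w')^2\,dw\,dw'+O(n^{-1/10}),$$
$$c_n\mathbb E[\tilde RX^2]=\int_\Lambda\bar g^3+O(n^{-1/10}).$$

Convolution with the integrable function $\bar g^2$ is bounded on $L^2$, and the $L^2$ norm of $\bar g\mathbf 1_{\Lambda^c}$ is $O(n^{-1/10})$. We may therefore extend the integrals to $\mathbb Z\times\mathbb R$ with the same error. The last identity in Lemma 3.5 (1) now gives
$$3\,\mathbb E\tilde R^2-\mathbb E[\tilde RX^2]=O(n^{-11/10}).$$
Together with (3.11), this proves (3.9). ∎

## 4. Proof of the two key propositions

### 4.1. Estimates from the log-gamma line ensemble

We use two classical facts. The first is Prékopa's theorem that marginals of log-concave functions are log-concave. The second is the Brascamp-Lieb inequality [BL]: under a density $e^{-U}$ with positive definite Hessian,
$$\operatorname{Var}F\le\mathbb E\langle DF,(\operatorname{Hess}U)^{-1}DF\rangle,$$
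where $DF$ is the gradient. Suppose that $\operatorname{Hess}U\ge\sum_eW_e\,Dr_e\otimes Dr_e$, with affine $r_e$ and positive functions $W_e$. By Cauchy-Schwarz, the inequality then implies
$$\operatorname{Var}\Big(\sum_ef_e(r_e)\Big)\le\mathbb E\sum_e\frac{f_e'(r_e)^2}{W_e}.\tag{4.1}$$
For the density in I5 we may take $W_e=e^{r_e}$.

**Lemma 4.1.** *The following statements hold.*

1. *The laws of $\varphi_n(0)$ and $\eta_n(0)$ are log-concave. In particular, they have all moments.*
2. *For $s,x,y\in\mathbb R$, $\ \mathbb Ee^{s(\varphi_n(x)-\varphi_n(y))}\le e^{3s^2|x-y|}$.*
3. *For $s,T>0$, $\ \mathbb E\exp\big(-sc_n\int_0^Te^{\eta_n}dx\big)\le(1+s)^{-c_nT}$.*
4. *Let $f\in C^1(\mathbb R)$ satisfy $f(0)=0$ and $|f'|\le|V'|$. For continuous $a$ with bounded support,*
$$\operatorname{Var}\Big(\sum_kc_k\int a_kf(\eta_k)\,dx\Big)\le\sum_kc_k\|a_k\|^2\,\mathbb E\big[f'(\eta_k)^2e^{-\eta_k}\big].$$

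**Proof.** (1) Log-concavity is preserved by affine maps and by weak limits, so this follows from I4 and I5.

(2) Assume $y<x$. Choose a smooth $\chi$ with $|\chi'|\le1$, $\chi(r)=r$ near $0$, and $\chi'$ supported in $[-1,1]$. Let
$$F_N=\sum_{z\in d\mathbb Z\cap[y,x)}\chi\big(\mathcal L^N_n(z+d)-\mathcal L^N_n(z)\big).$$
By I4, all these increments are small with probability tending to one. Hence $F_N$ converges weakly to $\mathcal H_n(x)-\mathcal H_n(y)$.

On the support of $\chi'$, the horizontal terms in (2.1) are at least $1/(ed')$, which tends to infinity. Fix $s$ and tilt the law by $e^{s'F_N}$, where $|s'|\le|s|$. For large $N$, the tilt removes at most half of the Hessian of each horizontal term. By (4.1), the tilted variance of $F_N$ is at most $2ed'(|x-y|/d+1)\le6|x-y|$. Integrating twice in $s'$ gives
$$\log\mathbb Ee^{s(F_N-\mathbb EF_N)}\le3s^2|x-y|.$$
This bound and tightness imply convergence of the means, so the bound passes to the limit. By stationarity, the centered limit is $\varphi_n(x)-\varphi_n(y)$.

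(3) Let $Y_N$ be the sum of the vertical terms in (2.1) with $k=n$ and $x\in[0,T)$. Multiplying the density by $\exp(-(e^b-1)Y_N)$ replaces $r_e$ by $r_e+b$ in these terms. The result is jointly log-concave in the array and $b$. By Prékopa's theorem,
$$b\mapsto\log\mathbb E\exp\big(-(e^b-1)Y_N\big)$$
is concave on $[0,\infty)$, so it lies below its tangent $-b\,\mathbb EY_N$ at zero. By I4, $Y_N$ converges weakly to $c_n\int_0^Te^{\eta_n}$. Fatou's lemma and I2 give $\liminf\mathbb EY_N\ge c_nT$. Take $e^b=1+s$.

(4) First suppose that $f'$ has compact support. Put $\eta_k^N(x)=\mathcal L^N_{k+1}(x+d)-\mathcal L^N_k(x)-\log c_k$, so that the vertical terms equal $d'c_ke^{\eta^N_k(x)}$. By (4.1),
$$\operatorname{Var}\Big(\sum_{k,x}d\,c_ka_k(x)f(\eta_k^N(x))\Big)\le\frac d{d'}\sum_{k,x}d\,c_ka_k(x)^2\,\mathbb E\Big[f'(\eta_k^N(x))^2e^{-\eta^N_k(x)}\Big].$$
Both $f$ and $f'(r)^2e^{-r}$ are bounded and continuous, so I4 gives the claim.

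For general $f$, multiply $f'$ by cutoffs increasing to one. The resulting functions are dominated by $V$, so the integrals converge in $L^1(\mathbb P)$. The variance is lower semicontinuous under this convergence. ∎

### 4.2. Proof of Proposition 3.1

Log-concavity is Lemma 4.1 (1), and (3.1) follows from Lemma 4.1 (2) by dyadic chaining.

Apply Chernoff's bound to Lemma 4.1 (3) with $1+s=e^r$. This gives
$$\mathbb P\Big(\frac1T\int_0^Te^{\eta_n}dx\le e^{-r}\Big)\le e^{-c_nTV(-r)}.$$
If $\eta_n(0)\le-2r$, then either this event occurs or $|\eta_n(x)-\eta_n(0)|>r$ for some $x\in[0,T]$. Choose $T=r/\sqrt{c_nV(-r)}$. Using (3.1) and $V(-r)\ge\frac13\min(r,r^2)$, we obtain
$$\mathbb P\big(\eta_n(0)\le-2r\big)\le C\exp\Big(-C^{-1}\sqrt n\,\min(r^2,r^{3/2})\Big).$$

In particular, $\mathbb Ee^{-\eta_n}<\infty$ for every $n$, and $\mathbb E(\eta_n)_-\le Cn^{-1/4}$. By I2,
$$\mathbb E(\eta_n)_+\le\mathbb E(e^{\eta_n}-1)_+=\mathbb E(1-e^{\eta_n})_+\le\mathbb E(\eta_n)_- .$$
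Thus $\mathbb E|\eta_n|\le Cn^{-1/4}$, and Borell's lemma gives (3.2).

For large $n$, (3.3) follows from (3.2). For the finitely many remaining $n$, its left side is finite. ∎

### 4.3. Proof of Proposition 3.2

Since $V'(y)^2e^{-y}=e^y+e^{-y}-2$, the bound (3.4) follows from Lemma 4.1 (4), (3.3) and approximation of $a$.

*Step 1: resampling.* For a test function $v$, define
$$\Phi(v)=X_{-v''+Av},\qquad S(v)=-\sum_k\int v_k''\varphi_k\,dx+\sum_kc_k\int\nabla v_k\,(e^{\eta_k}-1)\,dx .$$
Summation by parts and $\mathbb E\eta_k=-\mathbb EV(\eta_k)$ show that
$$S(v)=\Phi(v)+R(\nabla v).$$
In particular, $S(v)\in L^2(\mathbb P)$.

Condition on the exterior of a box containing the support of $v$. Let $F$ be a bounded functional with a bounded continuous derivative $\partial_vF$ in the direction $v$. By I1 and Gaussian integration by parts for Brownian bridges,
$$\mathbb E\,\partial_vF=\mathbb E\Big[F\sum_k\int\big(-v_k''\mathcal H_k+\nabla v_k\,e^{\mathcal H_{k+1}-\mathcal H_k}\big)dx\Big].$$
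The parabola in $\mathcal H_k$ contributes $t^{-1}\sum_k\int v_k=-\sum_kc_k\int\nabla v_k$ to the sum. Hence
$$\mathbb E[S(v)F]=\mathbb E\,\partial_vF .\tag{4.2}$$
Each $X_\nu$ has all moments and satisfies $\partial_vX_\nu=\langle\nu,v\rangle$. By truncation, (4.2) extends to the functionals $F$ in (3.6). In particular, $\mathbb E[S(v)\Phi(v)]=\mathcal E(v)$.

Next, apply (4.2) to $F=R(\nabla v)$ with $V'$ cut off to a compact set. As the cutoff is removed, these functionals converge in $L^2$, by Lemma 4.1 (4) and (3.3). We obtain from I2 that
$$\mathbb E[S(v)R(\nabla v)]=\sum_kc_k\|\nabla v_k\|^2\,\mathbb E[e^{\eta_k}-1]=0 .$$
It follows that
$$\mathbb E\,\Phi(v)^2=\mathcal E(v)+\mathbb E\,R(\nabla v)^2\le C\mathcal E(v).\tag{4.3}$$

*Step 2: extension.* Let $\mathcal D$ be the completion of the test functions under $\mathcal E$. For every source, $u^\mu$ belongs to $\mathcal D$ and represents the functional $\langle\mu,\cdot\rangle$; see the start of Appendix A. By (4.3), $\Phi$ extends to a bounded map $\mathcal D\to L^2(\mathbb P)$. By continuity, (3.5) and (3.6) hold with $\Phi(u^\mu)$ in place of $X_\mu$. It remains to prove that
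$$\Phi(u^\mu)=X_\mu .\tag{4.4}$$
This step rules out a random contribution from infinity.

*Step 3: a Liouville argument.* For $\mu=\delta_{(k,x)}$, let $h_k(x)=X_\mu-\Phi(u^\mu)$. By linearity, it suffices to prove that $h=0$. Since $G(k,k;0)$ is bounded, (3.2) and (4.3) give
$$\|h_k(0)\|_2\le Ck .\tag{4.5}$$
For a test function $v$, the source $-v''+Av$ has potential $v$, so it satisfies (4.4) by definition. Therefore $h''=Ah$ weakly, as an $L^2(\mathbb P)$-valued function.

Let $\int e^{ipx}\Pi(dp)$ be the spectral representation of the unitary group of shifts of $\varphi$. This group maps $h_k(0)$ to $h_k(x)$. For a bounded Borel set $E$, the equation $h''=Ah$ becomes the Laguerre recurrence on the range of $\Pi(E)$. Hence
$$\Pi(E)h_{n+1}(0)=\int_EL_n(-tp^2)\,\Pi(dp)\,h_1(0).$$
If $E\subset\{|p|\ge\varepsilon\}$, then $L_n(-tp^2)\ge\frac12\binom n2t^2\varepsilon^4$ on $E$. In view of (4.5), this forces $\Pi(E)h_1(0)=0$. Only the frequency $p=0$ remains, and $L_n(0)=1$. Thus $h_k(x)$ is a single random variable $Y$, independent of the choice of $(k,x)$.

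Let $\mu^T$ be the uniform probability measure on $\{1\}\times[0,T]$. Then $Y=X_{\mu^T}-\Phi(u^{\mu^T})$. The first term tends to zero in $L^2$ by I3. The second has variance at most $CG(\mu^T,\mu^T)$, which tends to zero because $G(1,1;x)\to0$ as $|x|\to\infty$. Hence $Y=0$. ∎

## 5. Applications to scaling limits and continuum polymers

### 5.1. Gaussian free field limits

For $y\in\mathbb R^3$, let $k_N(y)=1+\lfloor N(y_1^2+y_2^2)/(4t)\rfloor$ and define
$$\Psi_N(y)=N^{1/4}\Big(\mathcal H_{k_N(y)}(\sqrt Ny_3)-\mathbb E\,\mathcal H_{k_N(y)}(\sqrt Ny_3)\Big).$$
For a function $f$ on $\mathbb R^3$, let $\bar f$ be its average over rotations about the third axis.

**Theorem 5.1.** *The following statements hold.*

1. *Jointly over finitely many $f\in C_c(\mathbb R^3)$, the variables $\int f\Psi_N\,dy$ converge weakly to a centered Gaussian family with covariance*
$$t\iint\frac{\bar f_1(y)\,\bar f_2(y')}{|y-y'|}\,dy\,dy' .$$
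2. *As $n\to\infty$, the field $(j,y)\mapsto c_n^{1/4}\eta_{n+j}(y/\sqrt{c_n})$ converges in finite-dimensional distributions to the centered stationary Gaussian field with covariance $\bar g$.*

**Proof.** Part (2) follows from Theorem 2.2, Lemma 3.5 (3) and $\mathbb E\eta_n=O(n^{-1/2})$.

For (1), it suffices by linearity to treat one $f$. Write $\int f\Psi_N=X_{\mu^N}$. Substitute $\lambda=t\rho^2/N$ and $p=q/\sqrt N$ in formula (A.1) below to get
$$G(\mu^N,\mu^N)=\frac t\pi\int_{\mathbb R}\int_0^\infty\frac{|F_N(\rho,q)|^2}{\rho^2+q^2}\,e^{-t\rho^2/N}\rho\,d\rho\,dq,$$
where
$$F_N(\rho,q)=\int f(y)\,L_{k_N(y)-1}(t\rho^2/N)\,e^{-iqy_3}dy .$$

The power series of $L_k$ shows that $L_{k_N(y)-1}(t\rho^2/N)\to J_0(\rho\sqrt{y_1^2+y_2^2})$ locally uniformly, where $J_0$ is the Bessel function. Hence $F_N$ converges locally uniformly to the Fourier transform of $\bar f$, written in cylindrical coordinates.

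Each annulus on which $k_N$ is constant has area $4\pi t/N$. Parseval's identity and Cauchy-Schwarz therefore give
$$\iint|F_N|^2e^{-t\rho^2/N}\rho\,d\rho\,dq\le C\int f^2 .$$
So the region $\rho^2+q^2>M$ contributes $O(1/M)$, uniformly in $N$. We conclude that
$$G(\mu^N,\mu^N)\to\frac t{2\pi^2}\int_{\mathbb R^3}\frac{|\widehat{\bar f}(\zeta)|^2}{|\zeta|^2}\,d\zeta=t\iint\frac{\bar f(y)\bar f(y')}{|y-y'|}\,dy\,dy' .$$

If $f$ vanishes near the axis, Theorem 2.2 applies with $m$ of order $N$ and proves the claim. A general $f$ is the sum of such a function and a uniformly bounded one supported in a thin cylinder. By Theorem 2.2 with $m=1$ and the last display, the second part has arbitrarily small limiting variance. ∎

### 5.2. Non-intersecting continuum polymers

Let $\mathcal Z_n$ be the O'Connell-Warren partition function [OW] of $n$ non-intersecting continuum polymers of length $t$ that start and end at the origin. We normalize it by $\mathbb E\mathcal Z_n=(2\pi t)^{-n/2}$. By [Nic], in the form recalled in [DS, Section 1.1], $\log\mathcal Z_n$ has the law of $\sum_{k\le n}\varphi_k(0)$.

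**Corollary 5.2.** *We have*
$$\mathbb E\log\mathcal Z_n=-\frac4{3\pi}\sqrt t\,n^{3/2}+\mathfrak c(t)\,n+O(n^{9/10}).$$
*Moreover, $n^{-3/4}(\log\mathcal Z_n-\mathbb E\log\mathcal Z_n)$ converges weakly to a centered Gaussian with variance $8\sqrt t/(3\pi)$.*

**Proof.** The first claim follows by summing Theorem 2.1 (1). For the second, apply Theorem 2.2 with $m=n$ to the source $\sum_{k\le n}\delta_{(k,0)}$, and use Lemma 3.3. ∎

## Appendix A. The Gaussian covariance

For a source or a test function, set
$$\hat\mu(\lambda,p)=\sum_kL_{k-1}(\lambda)\int e^{-ipx}\mu_k(dx),\qquad d\mathfrak m=\frac1{2\pi}e^{-\lambda}d\lambda\,dp .$$
The $L_k$ form an orthonormal basis of $L^2(e^{-\lambda}d\lambda)$, so $\mathcal E(v)=\int(p^2+\lambda/t)|\hat v|^2d\mathfrak m$. Polynomials are dense in $L^2((1+\lambda)e^{-\lambda}d\lambda)$. Hence this transform identifies the complexification of $\mathcal D$ with $L^2((p^2+\lambda/t)\,d\mathfrak m)$.

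For a source, $|\hat\mu|$ is bounded by a polynomial in $\lambda$, so $\hat\mu/(p^2+\lambda/t)$ lies in this space. It represents $\langle\mu,\cdot\rangle$, and integration in $p$ identifies it with $u^\mu$. In particular,
$$G(\mu,\mu)=\mathcal E(u^\mu)=\int\frac{|\hat\mu|^2}{p^2+\lambda/t}\,d\mathfrak m .\tag{A.1}$$

**Proof of Lemma 3.3.** Let $\omega_j^s$ be the coefficient of $z^j$ in $(1-z)^{-s}$. For $s\in\{-\frac12,\frac12,\frac32\}$ we have $\omega^s_j=\Gamma(s)^{-1}j^{s-1}(1+O(1/j))$. The generating function of the Laguerre polynomials gives
$$L_n^{(s-1/2)}=\sum_{j=0}^n\omega^s_{n-j}L_j^{(-1/2)} .$$
The $L_j^{(-1/2)}$ are orthogonal for the weight $\lambda^{-1/2}e^{-\lambda}$, with squared norms $\sqrt\pi\,\omega_j^{1/2}$. Also $L_n-L_{n-1}=L_n^{(-1)}$ and $\sum_{k\le n}L_k=L_n^{(1)}$.

By (2.2), the quantities $G(n+1,n+1;0)$, $\sigma_n^2$ and $\sum_{k,l\le n+1}G(k,l;0)$ are therefore equal to
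$$\frac{\sqrt{\pi t}}2\sum_{j=0}^n\omega^{1/2}_{n-j}\,(\omega_j^s)^2$$
for $s=\frac12$, $-\frac12$ and $\frac32$ respectively.

For $s=\frac12$, the sum is $\pi^{-3/2}n^{-1/2}(\log n+O(1))$. For $s=\frac32$, it is asymptotic to the Riemann sum value $\frac{16}3\pi^{-3/2}n^{3/2}$. For $s=-\frac12$, we have $(\omega_j^{-1/2})^2=O(j^{-3})$ and
$$\sum_{j\ge0}(\omega_j^{-1/2})^2=\frac1{2\pi}\int_0^{2\pi}|1-e^{i\theta}|\,d\theta=\frac4\pi .$$
Splitting at $j=n/2$ shows that the sum is $\frac4\pi(\pi n)^{-1/2}+O(n^{-3/2})$. ∎

**Proof of Lemma 3.4.** The first claim follows from (A.1). For the second, take the Fourier transform in $x$, denoted by a tilde. For $p\ne0$ we have $p^2\tilde u_k+(A\tilde u)_k=\tilde\mu_k$. If $\mu_1=\dots=\mu_m$, then $\tilde u_k-\tilde\mu_1/p^2$ solves the homogeneous recurrence for $k\le m$. It thus equals $\beta(p)L_{k-1}(-tp^2)$ for $k\le m+1$, with some $\beta(p)$. For $k\le m$, it follows that
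$$|\nabla\tilde u_k(p)|=|\beta(p)|\sum_{j\ge1}\binom{k-1}{j-1}\frac{(tp^2)^j}{j!},$$
which is non-decreasing in $k$. Plancherel's theorem completes the proof. ∎

**Proof of Lemma 3.5.** (1) Estimating the integrand gives $|\bar g|\le C/(1+y^2)$. The function $\sin(\theta/2)e^{-2|y|\sin(\theta/2)}$ vanishes at $0$ and $2\pi$. Its derivative is bounded and has bounded variation, uniformly in $y$. Two integrations by parts give $|\bar g|\le C/j^2$.

Put $\kappa=2\sin(\theta/2)$. The Fourier transform of $\bar g$ in $j$ is $\frac\kappa2e^{-\kappa|y|}$, and Parseval's identity gives $\int\bar g^2=1/\pi$. The convolution of $\frac\kappa2e^{-\kappa|y|}$ with itself is $\frac\kappa4(1+\kappa|y|)e^{-\kappa|y|}$. Hence
$$\bar g*\bar g=\tfrac12\big(\bar g-y\,\partial_y\bar g\big).$$
Integration by parts in $y$ gives $\int y\,\bar g^2\partial_y\bar g=-\frac13\int\bar g^3$. Therefore $\int(\bar g*\bar g)\,\bar g^2=\frac23\int\bar g^3$.

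(2) We have $L_k-L_{k-1}=-(\lambda/k)L^{(1)}_{k-1}$. The polynomials $k^{-1/2}L^{(1)}_{k-1}$ form an orthonormal basis for the weight $\lambda e^{-\lambda}$. In this basis, multiplication by $\lambda/t$ is the nonnegative self-adjoint Jacobi operator $J$ with
$$J_{kk}=2c_k,\qquad J_{k,k+1}=-\sqrt{c_kc_{k+1}} .$$
By (2.2),
$$\sqrt{c_kc_l}\;g(k,l;x)=\tfrac12\big(\sqrt J\,e^{-|x|\sqrt J}\big)_{kl}.\tag{A.2}$$
Squaring, summing over $k$ and integrating in $x$ gives
$$\sum_kc_k\|g(k,n;\cdot)\|^2=\frac{(\sqrt J)_{nn}}{4c_n}=\frac{\sigma_n^2}2 .$$

(3) Let $\tilde J=J/c_n$. By (A.2),
$$\sqrt{\frac{c_kc_l}{c_n}}\;g\big(k,l;y/\sqrt{c_n}\big)=\int_{\mathbb R}\Big(\delta_{kl}-q^2(\tilde J+q^2)^{-1}_{kl}\Big)e^{iqy}\,\frac{dq}{2\pi}.$$
The same formula gives $\bar g(k-l,y)$ when $\tilde J$ is replaced by the operator $(\Delta v)_j=2v_j-v_{j+1}-v_{j-1}$ on $\mathbb Z$.

Fix $q\neq0$ and set
$$v_j=(\Delta+q^2)^{-1}_{jl}=\frac{\vartheta^{|j-l|}}{|q|\sqrt{4+q^2}},\qquad \vartheta+\vartheta^{-1}=2+q^2,\quad0<\vartheta<1 .$$
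In row $j\ge1$, the entries of $\tilde J$ and $\Delta$ differ by at most $C(1+|j-n|)/n$. This includes the missing entry in row $1$. The restriction of $v$ to $j\ge1$ decays exponentially, so it lies in the domain of $\tilde J$, and it satisfies $(\tilde J+q^2)v=\delta_l+\epsilon$ with
$$\|\epsilon\|_{\ell^2}\le Cn^{-9/10}\big(|q|^{-5/2}+q^{-2}\big).$$
Here we used $|l-n|\le n^{1/10}$ and the fact that $1-\vartheta$ is comparable to $\min(|q|,1)$.

The operators $q^2(\tilde J+q^2)^{-1}$ and $q^2(\Delta+q^2)^{-1}$ are contractions. The two integrands therefore differ by at most $\min(2,\|\epsilon\|_{\ell^2})$. The integral of this bound over $q$ is $O(n^{-9/25})=O(n^{-1/3})$. Since $\sqrt{c_kc_l}/c_n=1+O(n^{-9/10})$ and $\bar g$ is bounded, (3) follows. ∎
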